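\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\DeclareMathOperator{\kh}{Kh}
\DeclareMathOperator{\khr}{Khr}
\DeclareMathOperator{\SHI}{SHI}
\DeclareMathOperator{\KHI}{KHI}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lk}{lk}

\title{Khovanov homology detects the unknot\\ in every link complement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a knot in the complement of an arbitrary link $J\subset S^3$.
We show that $K$ bounds a disk disjoint from $J$ exactly when the rational
Khovanov homology of $K\cup J$, reduced at $K$, agrees with the Khovanov
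homology of $J$. If $K$ is null-homologous in the complement, it is enough
to compare dimensions. We use a differential operator on the Batson--Seed
complex to bound the homology of the links obtained by banding $K$ to $J$,
and sutured instanton homology to show that such a bound forces a splitting.
The statement about dimensions fails in characteristic $2$.
\end{abstract}

\section{Introduction}

\subsection{Statement of results}

Kronheimer and Mrowka \cite{KM} showed that the unknot is the only knot in
$S^3$ whose reduced Khovanov homology has rank $1$. We extend their theorem
from $S^3$ to the complement of any link.

Let $J\subset S^3$ be an oriented link, possibly empty, and let $K$ be an
oriented knot disjoint from $J$. We call $K$ \emph{trivial in
$S^3\setminus J$} if it bounds an embedded disk there. We write $\kh$ for
Khovanov homology \cite{Kh}, and $\khr(K\cup J)$ for the reduced homology
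\emph{with the basepoint on $K$}. Coefficients are rational unless indicated,
and $\kh(\emptyset)=\Q$.

\begin{theorem}\label{thm:main}
The knot $K$ is trivial in $S^3\setminus J$ if and only if
$\khr(K\cup J)\cong\kh(J)$ as bigraded vector spaces.
\end{theorem}

The same statement over $\Z$ follows at once. The gradings serve only to
control linking numbers, and the theorem is deduced from an ungraded one.

\begin{theorem}\label{thm:rank}
Suppose that $K$ has linking number zero with every component of $J$. Then
\[
   \dim\khr(K\cup J)\ \ge\ \dim\kh(J),
\]
with equality if and only if $K$ is trivial in $S^3\setminus J$.
\end{theorem}

The inequality is a consequence of the spectral sequence of Batson and Seed
\cite{BS}; our contribution is the case of equality. When $J$ is empty, this
is the theorem of \cite{KM}, which we use in the proof.

Since \cite{KM}, Khovanov homology has been shown to detect a number of
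particular links, among them the unlinks \cite{HN,BS}, the trefoils
\cite{BaS} and the forests of unknots \cite{XZ}. Cheng \cite{Cheng} has
recently shown that its torsion alone detects the unknot in $S^3$. The links
detected in this way have very small homology, whereas $J$ is unrestricted
here. The closest earlier result for arbitrary links is that of Lipshitz and
Sarkar \cite{LS}, who detect splitting spheres from a \emph{module} structure
on the homology with $\Z/2$ coefficients. Theorems~\ref{thm:main}
and~\ref{thm:rank} use only Betti numbers. Theorem~\ref{thm:rank} has a
counterpart in link Floer homology, due to Ni \cite{Ni}. One cannot simply
transfer it along a spectral sequence, because the spectral sequences for
$K\cup J$ and for $J$ might cancel different numbers of generators.

We compare Khovanov and Floer homology in a different way, by their growth in
a family of links. Given a band joining two components of a link $L$, let
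$L_n$ be the result of surgery on that band after $n$ full twists have been
put in it. We place the basepoint of $L_n$ on the fused component.

\begin{proposition}\label{prop:bounded}
Suppose that equality holds in Theorem~\ref{thm:rank}, and let $L=K\cup J$.
Then for every band joining $K$ to $J$, the sequence $\dim\khr(L_n)$ is
bounded.
\end{proposition}

\begin{proposition}\label{prop:unbounded}
If two components of a link $L$ are not separated by a sphere in
$S^3\setminus L$, then they can be joined by a band for which
$\dim\khr(L_n)$ is unbounded.
\end{proposition}

Proposition~\ref{prop:unbounded} is a rational analogue of the splitting
criterion in \cite{LS}. The idea of recognizing split links by twisting a
band, and the use of sutured hierarchies for this purpose, come from Wang's
work on link Floer homology \cite{Wang1}. The main new step is
Proposition~\ref{prop:bounded}. It depends on the choice of coefficients and
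of basepoint, and the following example shows that the theorem does too.

\begin{proposition}\label{prop:example}
There is a non-split link $K\cup J$ of linking number zero, with $K$ an unknot
and $J$ a square knot, for which:
\begin{enumerate}
\item[(a)] $\dim\khr(K\cup J;\Z/2)=\dim\kh(J;\Z/2)$;
\item[(b)] over any field, $\kh(K\cup J)$ has the same dimension as for the
split union of $K$ and $J$;
\item[(c)] the rational homology reduced at $J$ has the same dimension as for
the split union.
\end{enumerate}
\end{proposition}

Thus Theorem~\ref{thm:rank} has no analogue in characteristic $2$ or for
unreduced homology, and it does not extend to the detection of non-trivial
local knots.

Some questions remain. We do not know whether Theorem~\ref{thm:rank} holds in
odd characteristic, or whether the bigraded \emph{unreduced} homology detects
triviality of $K$. Nor do we classify the cases of equality when the linking
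numbers are non-zero. The Hopf link is one such case. For a meridian $K$ of a
knot $J$, equality reads $2\dim\khr(J)=\dim\kh(J)$, and whether this forces
$J$ to be unknotted is an open question of Kotelskiy, Watson and Zibrowius
\cite[Question~9.4]{KWZ}; see \cite[Remark~2.2]{Cheng}.

\subsection{Outline}

Section~\ref{sec:deformed} concerns the Batson--Seed deformation of the
Khovanov complex, with a variable weight $y$ on $K$. This complex carries a
first-order differential operator in $y$, which we compute after inverting
$y$. In section~\ref{sec:lattices} we show that, when equality holds, the
operator gives a connection on the reduced homology with no pole at $y=0$.
The homology, and the maps between its copies that arise from twisting a
band, are then independent of $y$. This proves
Proposition~\ref{prop:bounded}. Section~\ref{sec:instanton} proves
Proposition~\ref{prop:unbounded}, and section~\ref{sec:end} contains the
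proofs of the two theorems and the example.

\section{The deformed complex}\label{sec:deformed}

\subsection{Dots and saddles}

Let $(C,d)$ be the Khovanov complex of an oriented link diagram, built from
the Frobenius algebra $A=\Q[X]/(X^2)$. We ignore overall grading shifts, and
brackets denote graded commutators. Each edge $a$ of the diagram gives a chain
map $X_a$, and $C$ is free over $\Q[X_a]/(X_a^2)$. The reduced complex with
basepoint on $a$ is $C/X_aC$. Fix a checkerboard coloring, and set $x_a=X_a$
if the region to the left of $a$ is black, and $x_a=-X_a$ otherwise.

Write $d=\sum_c d_c$, where $d_c$ consists of the signed saddle maps at the
crossing $c$. Let $d_c^*$ consist of the reversed saddles, with the same
signs. These operators square to zero and commute with all the $x_a$, and
operators belonging to different crossings anticommute. If a strand enters
$c$ along $a$ and leaves along $b$, then
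\[
  [d_c,d_c^*]=X_a+X_b,\qquad (X_a-X_b)\,d_c^*=0 .
\]
The first identity is the neck-cutting relation, and the second holds because
both edges lie on the saddle. The colors to the left of $a$ and $b$ differ.
So for a choice of sign depending only on these colors, $\eta=\pm d_c^*$
satisfies
\begin{equation}\label{eq:eta}
  [d,\eta]=x_b-x_a,\qquad (x_a+x_b)\,\eta=0 .
\end{equation}

\subsection{A differential operator}

Take a diagram of $K\cup J$ in which $K$ does not cross itself. Starting from
a base edge $p$, let $x=x_0,x_1,\dots,x_{2m}=x_0$ be the operators of the
successive edges of $K$. Let $\eta_1,\dots,\eta_{2m}$ be the homotopies
\eqref{eq:eta} at its successive crossings, so that
$[d,\eta_i]=x_i-x_{i-1}$. Put
\[
   \xi=\sum_i\eta_i,\qquad e=\sum_{i<j}\eta_i\eta_j .
\]
Then $\xi^2=0$, $[d,\xi]=0$ and $[\xi,e]=0$. By \eqref{eq:eta},
\[
 [d,e]=\sum_j(x_{j-1}-x)\eta_j-\sum_i(x-x_i)\eta_i=-2x\xi .
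\]
We therefore have a complex and an endomorphism
\[
   \bC=(C[y],\,D=d+y\xi),\qquad v=2x\,\frac{\partial}{\partial y}-e,
\]
with $[D,v]=0$. The operator $v$ commutes with every $x_a$. Since each $\eta$
in \eqref{eq:eta} anticommutes with $\xi$, the operators $x_a$ belonging to
any one component of the link are still homotopic on $\bC$.

\begin{remark}
The differential $D$ is that of Batson and Seed \cite{BS}, with the weight
treated as a variable as in \cite{GH}. The operator $v$ is a version, for a
single component, of the operator of Gorsky, Hogancamp and Mellit \cite{GHM},
which Sano has adapted to Khovanov homology (see \cite{Sano}).
\end{remark}

\subsection{Changing a crossing}

Let $c$ be the $i$th crossing on $K$, let $\sigma=\pm1$ be its sign, and let
$a,b$ be the two edges of $J$ at $c$. Primes will refer to the diagram with
$c$ changed.

\begin{lemma}\label{lem:change}
There is an isomorphism of complexes $g:\bC[y^{-1}]\to\bC'[y^{-1}]$ for which
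$gvg^{-1}$ is homotopic to
\[
   v'-\frac{1}{2y}\bigl(x_{i-1}+x_i-\sigma(x_a+x_b)\bigr).
\]
Both $g$ and the homotopy commute with $y$ and with all the edge operators.
\end{lemma}

\begin{proof}
The two diagrams have the same resolutions, so we identify their chain groups.
We may choose the signs in the new cube so that $d'_c=\eta_i$ and
$\eta_i'=d_c$, the operators at other crossings being unchanged. (Different
sign choices are related by a diagonal change of basis, which respects all of
our operators.) Let $P$ be the projection onto the resolutions that take the
$1$-smoothing at $c$ in the original diagram, and put $g=(1-P)+yP$. Then
$gd_cg^{-1}=yd_c$ and $g\eta_ig^{-1}=y^{-1}\eta_i$, so $gDg^{-1}=D'$.

The terms of $e$ containing $\eta_i$ add up to $u\eta_i$, where
$u=\sum_{j<i}\eta_j-\sum_{j>i}\eta_j$. Also
$g\,\partial_y\,g^{-1}=\partial_y-P/y$. Hence
\[
   gvg^{-1}-v'=-\frac1y\bigl(2xP+u(\eta_i-yd_c)\bigr).
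\]
We have $[D',u]=x_{i-1}+x_i-2x$ and $[D',P]=\eta_i-yd_c$, so
\[
   2xP+u(\eta_i-yd_c)=(x_{i-1}+x_i)P-[D',uP].
\]
Finally, $x_{i-1}+x_i$ equals $x_a+x_b$ on the oriented smoothing of $c$, and
equals $-(x_a+x_b)$ on the other smoothing. The oriented smoothing is the
$0$-smoothing exactly when $\sigma=1$. Therefore
$2(x_{i-1}+x_i)P=x_{i-1}+x_i-\sigma(x_a+x_b)$.
\end{proof}

\subsection{Removing the unknot}

We say that a diagram of $K\cup J$ is a \emph{belt diagram} if some disk in
the plane meets it in $m$ vertical strands of $J$ together with the circle
$K$, which passes over all $m$ strands and returns under all of them. Such
diagrams exist whenever $K$ is unknotted in $S^3$. We take $p$ to be the
leftmost edge of $K$, and we fix a point $q$ of $J$ outside the disk, with
edge operator $x_q$.

If $Z$ is a complex on which $x_q$ acts with square zero, let $Z^{(N)}$ be the
total complex of
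\[
  Z\xrightarrow{\,x_q\,}Z\xrightarrow{\,x_q\,}\cdots\xrightarrow{\,x_q\,}Z
  \qquad(N\text{ copies}).
\]
These are finite versions of the unrolled complex of \cite{LS}. Chain maps and
homotopies that commute with $x_q$ pass to $Z^{(N)}$, and there is a natural
exact sequence
\begin{equation}\label{eq:ses}
   0\to Z\to Z^{(N+1)}\to Z^{(N)}\to0 .
\end{equation}
Let $C(J)$ be the complex of the diagram with $K$ erased, and put
$W_N=H(C(J)^{(N)})$. From now on we write $A=\Q[x]/(x^2)$.

\begin{proposition}\label{prop:generic}
For a belt diagram, there is a homotopy equivalence
\[
   \bC[y^{-1}]\simeq C(J)\otimes A[y^{\pm1}]
\]
in which the maps and homotopies commute with $x$, $x_q$ and $y$. If $K$ has
linking number zero with each component of $J$, then the induced isomorphism
$H(\bC^{(N)})[y^{-1}]\cong W_N\otimes A[y^{\pm1}]$ carries $v$ to
\begin{equation}\label{eq:nabla}
    2x\nabla,\qquad \nabla=\frac{\partial}{\partial y}-\frac{m}{2y}.
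\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:change} at each of the $m$ crossings where $K$ passes
under $J$. We arrive at a diagram in which $K$ lies above $J$, with complex
$\bC^+$ and operator $v^+$. On the homology of the $N$-fold complexes, all the
edges of a component $J_k$ of $J$ give the same operator $z_k$, and all the
edges of $K$ give $x$. The signs of the crossings of $K$ under $J_k$ add up to
$\lk(K,J_k)$. So on homology $v$ becomes
\[
    v^+-\frac{m\,x}{y}+\frac1y\sum_k\lk(K,J_k)\,z_k .
\]
It remains to identify $\bC^+$ with $C(J)\otimes A[y]$ so that $v^+$ becomes
$2x\partial_y$.

We work in Bar-Natan's category of dotted cobordisms for the disk
\cite{BN1,BN2}, where $\xi$ and $e$ are defined. In the new diagram, $m$
Reidemeister~II moves pull $K$ to the left, off the vertical strands, without
disturbing a point of $p$. They give a strong deformation retraction, with
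inclusion $\iota$, projection $\pi$ and homotopy $h$, onto the complex $B_0$ of
a crossingless tangle. These three maps commute with $x$. The complex $B_0$
lies in a single homological degree, so its endomorphisms of non-zero
homological degree vanish.

Now perturb the differential by $y\xi$. The operator $h\xi$ lowers homological
degree by $2$, so it is nilpotent, and the homological perturbation lemma
applies. It gives a deformation retraction $(\iota_y,\pi_y,h_y)$ onto
$B_0[y]$, polynomial in $y$ and commuting with $x$. If $y$ is given
homological degree $2$, then $\iota_y$ and $\pi_y$ have degree $0$. The
perturbed differential on $B_0[y]$ is zero, because its coefficients have odd
degree. Moreover
\[
  \pi_y v^+\iota_y
   =2x\partial_y+\pi_y\bigl(2x(\partial_y\iota_y)-e\,\iota_y\bigr).
\]
The coefficient of $y^k$ in the last term has degree $-2-2k$, so it vanishes
also. Gluing in the part of the diagram outside the disk gives the required
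equivalence. It commutes with $x_q$ because $q$ is outside the disk.
\end{proof}

\section{Twisted bands and Khovanov homology}\label{sec:lattices}

\subsection{The inequality}

\begin{lemma}\label{lem:unknot}
For any $K$ and $J$ we have $\dim\khr(K\cup J)\ge\dim\kh(J)$. If equality
holds, then $K$ is unknotted in $S^3$.
\end{lemma}

\begin{proof}
The exact sequence relating reduced and unreduced homology, and the spectral
sequence of \cite[Theorem~1.1]{BS}, give
\[
 2\dim\khr(K\cup J)\ge\dim\kh(K\cup J)\ge\dim\kh(K)\cdot\dim\kh(J).
\]
By Lee's theorem \cite{Lee}, $\kh(K)$ has dimension at least $2$ in
homological degree $0$. This proves the inequality, and shows that in the case
of equality $\kh(K)$ is $2$-dimensional and lies in degree $0$.

By cancellation, the complex of $K$ is equivalent over $A$ to
$\khr(K)\otimes A$ with a differential $b\otimes x$, for some endomorphism $b$
of $\khr(K)$ of homological degree $1$. Its homology is
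$\ker b\oplus\operatorname{coker}b$. So $b$ has a single Jordan block, whose
two ends lie in the same degree. Thus $\dim\khr(K)=1$, and $K$ is unknotted by
\cite{KM}.
\end{proof}

\subsection{Lattices with a connection}

In the rest of this section we assume that the linking numbers of $K$ vanish
and that $\dim\khr(K\cup J)=\dim\kh(J)$. Choose any belt diagram and any point
$q$ as above. The number $m$ is even. Put
\[
   F_N=H(\bC^{(N)}/x),\qquad G_N=H(\bC^{(N)}).
\]
These are finitely generated $\Q[y]$-modules, and
Proposition~\ref{prop:generic} identifies their localizations with
$W_N[y^{\pm1}]$ and $W_N\otimes A[y^{\pm1}]$. In particular, their torsion is
killed by a power of $y$.

\begin{lemma}\label{lem:lattice}
If $F_N$ is torsion-free, then its image in $W_N[y^{\pm1}]$ is
$y^{m/2}\,W_N[y]$.
\end{lemma}

\begin{proof}
Since $\bC^{(N)}$ is free over $A$, there is a long exact sequence
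\[
   \cdots\to F_N\xrightarrow{\,x\,}G_N\to F_N\xrightarrow{\,b\,}F_N\to\cdots .
\]
By Proposition~\ref{prop:generic}, the map $b$ vanishes after inverting $y$.
Its target is torsion-free, so $b=0$. Hence $G_N$ is torsion-free, and we may
regard both modules as contained in their localizations. The sequence then
says that $G_N$ maps onto $F_N$, and that
\[
    G_N\cap xW_N[y^{\pm1}]=xF_N .
\]
Given $f\in F_N$, choose a lift $f+xf'\in G_N$. The operator $v$ preserves
$G_N$, and by \eqref{eq:nabla} it sends this lift to $2x\nabla f$. It follows
that $\nabla f\in F_N$.

Thus $\Lambda=y^{-m/2}F_N$ is a finitely generated submodule of
$W_N[y^{\pm1}]$ that is preserved by $\partial_y$. No element of $\Lambda$ has
a pole, for otherwise its derivatives would have poles of unbounded order. So
$\Lambda\subset W_N[y]$. For each $w\in W_N$, some $y^kw$ with $k\geq 0$ lies
in $\Lambda$, and differentiating $k$ times shows that $w\in\Lambda$.
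\end{proof}

\begin{lemma}\label{lem:allN}
For every $N\ge1$,
\[
    \dim H\bigl((C/x)^{(N)}\bigr)=\dim W_N\le2\dim\khr(J),
\]
where $J$ has its basepoint at $q$.
\end{lemma}

\begin{proof}
The complex $\bC^{(N)}/x$ is free over $\Q[y]$ and specializes to
$(C/x)^{(N)}$ at $y=0$. By the universal coefficient theorem, the asserted
equality holds if and only if $F_N$ is torsion-free. For $N=1$, the equality
is our hypothesis.

Suppose that $F_N$ is torsion-free. From \eqref{eq:ses} we obtain a connecting
map $\delta:F_N\to F_1$ and an exact sequence
\[
   0\to\operatorname{coker}\delta\to F_{N+1}\to\ker\delta\to0 .
\]
The equivalence in Proposition~\ref{prop:generic} commutes with $x_q$. So the
localization of $\delta$ is $\delta_J\otimes1$, where $\delta_J:W_N\to W_1$ is
the connecting map for $C(J)$. By Lemma~\ref{lem:lattice}, $\delta$ itself is
\[
    \delta_J\otimes1:\ y^{m/2}W_N[y]\longrightarrow y^{m/2}W_1[y].
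\]
Its kernel and cokernel are free, so $F_{N+1}$ is free. The equality follows
by induction.

For the inequality, write $A_q=\Q[x_q]/(x_q^2)$, so that
$C(J)^{(N)}=C(J)\otimes_{A_q}A_q^{(N)}$. The complex $A_q^{(N)}$ has a
two-step filtration whose quotients are each quasi-isomorphic to $A_q/(x_q)$.
As $C(J)$ is bounded and free over $A_q$, we obtain a filtration of
$C(J)^{(N)}$ whose two quotients each have homology $\khr(J)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}

By Lemma~\ref{lem:unknot}, we may take $K$ to be a round circle. Shrink the
given band towards $K$, dragging $J$ with it. After a further isotopy, we have
a belt diagram of $L$ in which the band is a short planar rectangle joining
the edge $p$ to an edge of $J$. Let $q$ be on that edge.

A diagram of $L_n$ is obtained by replacing the rectangle with a twist region
of $N=2|n|$ crossings. Let $E$ be the crossingless tangle that restores $L$,
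and $I$ the one that gives $L_0$. By the standard simplification
\cite{Kh,BN2}, the complex of the twist region is homotopy equivalent to
\[
   I\longrightarrow E\xrightarrow{X_q-X_p}E\xrightarrow{X_q+X_p}E
    \longrightarrow\cdots\longrightarrow E,
\]
with $N$ copies of $E$, or to the same complex with its arrows reversed. Place
the basepoint of $L_n$ at an end of the twist region on $p$, and pass to the
reduced complex. This sets $X_p=0$. After adjusting signs, the copies of $E$
form the complex $(C/x)^{(N)}$. By Lemma~\ref{lem:allN},
\[
    \dim\khr(L_n)\le\dim\khr(L_0)+2\dim\khr(J)
\]
for all $n$. \qed

\section{Twisted bands and instanton homology}\label{sec:instanton}

\subsection{Sutured manifolds}

We use the instanton homology $\SHI(M,\gamma)$ of a balanced sutured manifold,
with complex coefficients \cite{KMs}. For a link $L$, the group $\KHI(L)$ is
$\SHI$ of the exterior, with two meridional sutures on each boundary torus.
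Following Juh\'asz \cite{Ju}, we call a decomposing surface \emph{good} if it
has no closed components and each of its boundary circles meets both
$R_+(\gamma)$ and $R_-(\gamma)$. Decomposing a balanced sutured manifold along
a good surface gives another balanced one. We quote four results.

\begin{enumerate}
\item[(i)] If $(M',\gamma')$ is obtained from $(M,\gamma)$ by decomposing along
a good surface, then $\dim\SHI(M',\gamma')\le\dim\SHI(M,\gamma)$
\cite[Propositions~6.9 and~7.11]{KMs}.

\item[(ii)] For a solid torus with two sutures, each winding $k\ge1$ times
along the core, $\SHI$ has dimension $k$ \cite{Li}.

\item[(iii)] For an $l$-component link with any basepoint,
$\dim\KHI(L)\le2^{l-1}\dim\khr(L)$. This is Xie's extension \cite{Xie} of the
inequality proved for knots in \cite{KM}.

\item[(iv)] A connected, taut, balanced sutured manifold can be reduced to a
ball with one suture by finitely many decompositions along connected,
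non-separating, good surfaces.
\end{enumerate}

Statement (iv) is Gabai's hierarchy \cite[Theorems~3.13 and~4.2]{Ga}. His
surfaces are connected with homologically non-trivial boundary, and hence
non-separating. Their closed intersections with each component of $R(\gamma)$
are parallel, coherently oriented and non-separating. By
\cite[Lemma~4.5]{Ju}, they can therefore be made good without changing the
decomposed manifolds. (Any decomposition along a separating product disk can
be omitted, since later surfaces can be moved off its traces.) The hierarchy
ends in a connected product, which non-separating product disks reduce to a
ball.

\subsection{Choosing the band}

Let $(M,\gamma)$ be balanced, and let $\alpha\subset M$ be a properly embedded
arc with both ends on the sutures. Remove a thin neighborhood of $\alpha$, and
reconnect the sutures by two parallel arcs along the resulting tube, so that
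each of $R_\pm(\gamma)$ gains a band. The ways of doing this differ by full
twists. Fixing one of them, we obtain balanced sutured manifolds
$M[\alpha,n]$ for $n\in\Z$.

\begin{lemma}\label{lem:arc}
If $(M,\gamma)$ is connected, taut and balanced, then any two distinct points
on its sutures are joined by an arc $\alpha$ for which
$\dim\SHI(M[\alpha,n])\to\infty$ as $|n|\to\infty$.
\end{lemma}

\begin{proof}
We use induction on the length of a sequence as in (iv). If $M$ is a ball with
one suture, take $\alpha$ unknotted. Then $M[\alpha,n]$ is the sutured
complement of an unknotted annulus with $n+n_0$ full twists, for some constant
$n_0$, and (ii) applies.

Otherwise, let $S$ be the first surface in the sequence, and $(M',\gamma')$ the
result of decomposing along it. After a small isotopy, $S$ misses the two
points, which then lie on the sutures of $M'$. Since $S$ is non-separating,
$M'$ is connected, and the induction hypothesis provides an arc
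$\alpha\subset M'$. Regard it as an arc in $M$ disjoint from $S$. Then $S$ is a
good surface in $M[\alpha,n]$, and decomposing along it gives $M'[\alpha,n]$.
The lemma follows from (i).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:unbounded}}

Write $L$ as a split union of non-split links. The two given components belong
to the same one. The others only multiply $\dim\khr(L_n)$ by a positive
constant, so we may suppose that $L$ is non-split.

Let $F$ be a Seifert surface for $L$, possibly disconnected but without closed
components, of maximal Euler characteristic. Its sutured complement
$(M,\gamma)$ is balanced, with one suture for each component of $L$. It is
connected by Alexander duality and irreducible because $L$ is non-split, and
it is taut by the choice of $F$. Apply Lemma~\ref{lem:arc} to a point on each
of the two relevant sutures.

Attach a band to $F$ along the resulting arc $\alpha$, respecting orientations,
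and give it $n$ full twists. We obtain a Seifert surface for $L_n$ whose
sutured complement is $M[\alpha,n]$. A Seifert surface without closed
components is a good surface in the link exterior. So (i) and (iii) give
\[
   \dim\SHI(M[\alpha,n])\le\dim\KHI(L_n)\le2^{l-1}\dim\khr(L_n),
\]
where $l$ is the number of components of $L_n$, which is independent of $n$.
The left-hand side is unbounded. \qed

\section{Detection, and an example}\label{sec:end}

\subsection{Proofs of the theorems}

If $K$ is trivial in $S^3\setminus J$, then a diagram in which $K$ has no
crossings shows that $\khr(K\cup J)\cong\kh(J)$, over any ring. So only the
converse statements need proof.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The inequality is in Lemma~\ref{lem:unknot}. If equality holds, then
Propositions~\ref{prop:bounded} and~\ref{prop:unbounded} show that each
component of $J$ is separated from $K$ by a sphere in the link complement. So
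$K$ by itself is one of the non-split pieces of $K\cup J$. It is unknotted by
Lemma~\ref{lem:unknot}, and therefore bounds a disk disjoint from $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\khr(K\cup J)\cong\kh(J)$. Then $K$ is unknotted, by
Lemma~\ref{lem:unknot}. Taking Euler characteristics, we see that $K\cup J$
has the same Jones polynomial as the split union of $J$ and an unknot.
For a link $L$ with components $K_1,\dots,K_l$, Murakami's formulae \cite{Mu}
for the derivatives of the Jones polynomial at $1$ give
\[
  \frac{d^2}{ds^2}\Big|_{s=0}\log|V_L(e^s)|
   =\frac{l-1}{4}+\frac34\sum_{i<j}\lk(K_i,K_j)^2-6\sum_i a_2(K_i),
\]
where $a_2$ is the quadratic coefficient of the Conway polynomial. Comparing
our two links, we find that $\sum_k\lk(K,J_k)^2=0$. Theorem~\ref{thm:rank} now
applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:example}}

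Let $J$ be the square knot, drawn as the pretzel knot $P(3,-3,0)$, and let $K$
encircle the two strands of its third column. These strands are the sides of
a band joining the two components of the unlink $P(3,-3)$, so $\lk(K,J)=0$. A
full twist along $K$ turns $J$ into $P(3,-3,\pm2)$, which is the prime knot
$8_{20}$ or its mirror image. Hence $K\cup J$ is not split.

The calculation rests on a splitting of the kind used for band sums in
\cite{HW,Wang2}. Work over any field, in the category of dotted cobordisms
between four-ended tangles. Let $I$ be the tangle formed by the two strands,
$E$ the other crossingless tangle, and $B$ the complex of $I\cup K$. Let $T$ be
the complex of the rest of the diagram, and write $\langle T,Z\rangle$ for the
Khovanov complex obtained by gluing $T$ to $Z$. We use a reflection to view
$T$ in the same category as $E$, so that $\langle T,E\rangle=\Hom(E,T)$.

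The homology of this complex is that of the two-component unlink, and is free
of rank one over $\Hom(E,E)=A\otimes A$. A generator is a map $E\to T$ whose
cone $T_0$ has $\Hom(E,T_0)$ acyclic. The complex $\Hom(T_0,E)$ is dual to
this one, so it is acyclic too. It follows that
\[
    T\simeq E\oplus T_0,\qquad H\langle T_0,E\rangle=0 .
\]
Put $w=\dim H\langle T_0,I\rangle$. Gluing $E$ to $I$ gives an unknot, and
gluing it to $I\cup K$ gives a two-component unlink. So
\[
   \dim\kh(J)=2+w,\qquad
   \dim\kh(K\cup J)=4+\dim H\langle T_0,B\rangle .
\]

We claim that, after delooping and cancellation \cite{BN2}, $B$ consists of two
copies of $I$ and some copies of $E$. To count the former, we set $E$ and the
dots on $I$ equal to zero and take homology. The tangle $I\cup K$ is the braid
$\sigma_2\sigma_1^2\sigma_2$ with its third strand closed. The resolutions that
survive are $I$ with a circle, once in each of the degrees $0,2,4$, and $I$
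alone, twice in each of the degrees $1,3$. The resulting complex has dimension
$2$ in each of five degrees. Its four differentials are alternately merges and
splits, and each has rank $1$. Its homology has dimension $2$, as claimed.

Since $\langle T_0,E\rangle$ is acyclic, we get
$\dim H\langle T_0,B\rangle\le2w$, and so
$\dim\kh(K\cup J)\le2\dim\kh(J)$. The opposite inequality is in \cite{BS}.
This proves (b). Over $\Z/2$, the reduced homology has half the dimension of
the unreduced homology \cite{Sh}, and (a) follows.

For (c), put the basepoint $q$ at an end of the tangle, and reduce all the
glued complexes there. The same count bounds the dimension of the reduced
homology of $K\cup J$ by $2\dim\khr(J)$. For the opposite inequality,
Proposition~\ref{prop:generic} shows that $H(\bC/x_q)$ has rank
$2\dim\khr(J)$ over $\Q[y]$, and the dimension of the homology at $y=0$ is at
least this rank. \qed

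\end{document}
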